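\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[A dimension-free energy gap]
{A dimension-free energy gap for the Allen-Cahn equation and for minimal cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bounded solution of $-\Delta u=u-u^3$ in all of $\R^n$ is
one-dimensional if its energy density at infinity is at most $21/20$. This holds for
every $n$, with no assumption of stability, monotonicity, or symmetry. Saddle-shaped
solutions show that the best such constant is at most $\sqrt2$.

The result follows from a geometric one. At a singular point of a stationary integral
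varifold, of any dimension and codimension, the density is larger than $26/25$, and
larger than $21/20$ for hypersurfaces. The same constants bound the volume of minimal
submanifolds of spheres, and they are admissible thresholds in a curvature estimate for
mean curvature flow. Whether they can be replaced by $\sqrt2$ remains open.
\end{abstract}

\maketitle

\section{Introduction}

We study bounded solutions of the Allen-Cahn equation
\begin{equation}\label{eq}
-\Delta u=u-u^3\quad\text{in }\R^n,\qquad n\geq2,
\end{equation}
and the way in which their rigidity depends on the dimension. We call $u$
\emph{one-dimensional} if $u\equiv\pm1$ or $u(x)=\tanh((e\cdot x-a)/\sqrt2)$ for a unit
vector $e$ and some $a\in\R$. The \emph{density at infinity} of $u$ is
$$
\Theta(u):=\lim_{R\to\infty}\frac{1}{\sigma_0\,\omega_{n-1}R^{n-1}}
\int_{B_R}\left\{\frac12|\nabla u|^2+\frac14(1-u^2)^2\right\}dx ,
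$$
where $\sigma_0=2\sqrt2/3$ and $\omega_{n-1}$ is the volume of the unit ball of
$\R^{n-1}$. The limit exists in $[0,\infty]$ by the monotonicity formula of
Modica~\cite{Mo}. It equals $1$ for the nonconstant one-dimensional solutions.

The simplest solutions which are not one-dimensional are the saddle-shaped ones. They
are defined in $\R^{2m}$ and vanish exactly on the Simons cone
$$
{\mathcal C}_m=\{(x^1,x^2)\in\R^m\times\R^m:|x^1|=|x^2|\};
$$
see Cabr\'e and Terra~\cite{CT}. Cabr\'e~\cite{C2} proved that there is only one in each
even dimension and that it is stable when $2m\geq14$, and he asked whether it minimizes
the energy when $2m\geq8$. Stability in dimensions $8$, $10$, and $12$ was obtained by
Liu, Wang, and Wei~\cite{LWW}, and minimality has recently been proved by Lee and
Sarnataro~\cite{LS}. On the other hand, for $n\leq7$ all minimizers are one-dimensional
by a theorem of Savin~\cite{Sa}, and the same is proved for stable solutions in the
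recent preprint~\cite{OA}.

Thus, from dimension $8$ on, not even minimality forces one-dimensional symmetry. What
remains true in every dimension is the following gap theorem.

\begin{theorem}[\textbf{Wang \cite{Wa}}]\label{wang}
For every $n$ there exists $\delta_n>0$ such that every bounded solution of \eqref{eq}
with $\Theta(u)\leq1+\delta_n$ is one-dimensional.
\end{theorem}

The constant $\delta_n$ comes from a compactness argument, which does not prevent it
from tending to $0$ as $n\to\infty$. In the opposite direction, the asymptotic behavior
found in \cite{CT} shows that the saddle-shaped solution has the same density as
${\mathcal C}_m$, and
\begin{equation}\label{simons}
\Theta({\mathcal C}_m)=\frac{|S^{m-1}|^2}{2^{m-1}|S^{2m-2}|}\longrightarrow\sqrt2
\qquad\text{as }m\to\infty .
\end{equation}
See Farina~\cite{F} for such densities and for related questions. It is natural to ask
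whether high dimensions contain solutions with much less energy than the saddle-shaped
ones, with densities approaching $1$. Our first main result states that they do not.

\begin{theorem}\label{main}
Let $n\geq2$ be arbitrary, and let $u$ be a bounded solution of \eqref{eq} with
$\Theta(u)\leq 21/20$. Then $u$ is one-dimensional.
\end{theorem}

We deduce it from a statement on minimal varieties, which is our second main result and
holds in every codimension. Throughout the paper, for $d$-dimensional objects in $\R^N$
with $d<N$, we set
\begin{equation}\label{const}
(\Lambda,b):=
\begin{cases}
(21/20,\ 1)&\text{if }N=d+1,\\
(26/25,\ 3/2)&\text{if }N\geq d+2.
\end{cases}
\end{equation}

\begin{theorem}\label{gap}
{\rm (a)} Let $M$ be a closed immersed minimal submanifold of $S^{N-1}$, of dimension
$d-1$, which is not totally geodesic. Then $|M|>\Lambda\,|S^{d-1}|$.

{\rm (b)} Let $V$ be a stationary integral $d$-varifold in an open subset of $\R^N$. At
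each point of its support, the density of $V$ is either equal to $1$ or larger than
$\Lambda$.
\end{theorem}

The existence of a gap depending on the dimensions is part of the regularity theorem of
Allard~\cite{Al}. Cheng, Li, and Yau~\cite{CLY} found an explicit gap in (a), but it
tends to $0$ very quickly as $d\to\infty$. For hypersurfaces, a conjecture of Solomon
and Yau predicts that the least volume in (a) is that of a product of two spheres. It
was proved in $S^3$ by Marques and Neves~\cite{MN}. Ilmanen and White~\cite{IW} obtained
the bound $\sqrt2$, in all dimensions, for area-minimizing hypercones with an isolated
singularity whose complement has a component with noncontractible link. Bernstein and
Wang~\cite{BW} removed the minimizing hypothesis in low dimensions. In both works the
topological assumption is used to force a singularity in a mean curvature flow.
Theorem~\ref{gap} needs neither topology nor minimality of area, and we do not know of
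an earlier bound in this generality which is independent of the dimension.

The same method applies to mean curvature flow. Let $\Sigma\subset\R^N$ be a
$d$-dimensional submanifold, with second fundamental form $A$ and mean curvature vector
$H=\tr A$. For $p\in\R^N$ and $t>0$ we write
$$
G(x):=(2\pi t)^{-d/2}e^{-|x-p|^2/(2t)},\qquad Z:=H+\frac{(x-p)^\perp}{t}.
$$
The \emph{entropy} of $\Sigma$ is the supremum of the Gaussian area $\int_\Sigma G$ over
all $p$ and $t$. It does not increase along the flow.

\begin{theorem}\label{flow}
Let $(M_\tau)_{0\leq\tau\leq\tau_0}$ be a smooth mean curvature flow of properly immersed
$d$-dimensional submanifolds of $\R^N$, with bounded curvature and with entropy at most
$\Lambda$. Then
$$
|A|^2\leq\frac{15}{\tau}\qquad\text{on }M_\tau,\quad 0<\tau\leq\tau_0 .
$$
\end{theorem}

This is a global version of the regularity theorem of White~\cite{Wh} in which neither
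the threshold nor the constant depends on $d$ or $N$. In particular, every nonflat
proper self-shrinker with bounded curvature has entropy larger than~$\Lambda$.

The key ingredient in all these results is the following inequality. Here and below,
$$
\Gamma(s):=\frac{s}{\pi+2s}\qquad\text{for }s\geq0 .
$$

\begin{proposition}\label{key}
Let $\Sigma\subset\R^N$ be either a properly immersed $d$-dimensional submanifold without
boundary and with polynomial volume growth, or the cone, with its vertex removed, over a
closed immersed submanifold of $S^{N-1}$ of dimension $d-1\geq1$. Let $p\in\R^N$, $t>0$,
and $F:=\int_\Sigma G$. Then
\begin{equation}\label{keyineq}
F\log F+\frac t2\int_\Sigma|Z|^2G\ \geq\ \int_\Sigma\Gamma(t|A|^2)\,G .
\end{equation}
\end{proposition}

With $0$ on the right-hand side, \eqref{keyineq} is the logarithmic Sobolev inequality
of Brendle~\cite{Br2} applied to a Gaussian. Our proof follows his. It rests on the ABP
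method, which Cabr\'e~\cite{C1} used for the isoperimetric inequality and
Brendle~\cite{Br1} extended to submanifolds. The new point is that we do not discard the
error in the arithmetic-geometric mean inequality. After integration over the normal
space, this error is bounded below by a function of $|A|^2$ alone. The idea that
curvature lowers the Jacobian of a normal map goes back to Heintze and Karcher~\cite{HK}.

Let us explain how \eqref{keyineq} produces a gap. By the monotonicity formula of
Huisken~\cite{Hu}, its left-hand side equals $F\cdot(t\log F)'$. We center the Gaussian
at a point where $|A|^2$ has its largest value $K$. The inequality of Simons keeps the
Gaussian mean of $|A|^2$ comparable to $K$ for $t\leq1/K$, and hence $F$ must grow by a
definite amount. The dimension enters neither step.

Our constants are not sharp. In view of \eqref{simons}, one expects saddle-shaped
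solutions to be asymptotically optimal, but our method does not reach this.

\medskip
\noindent\textbf{Open Question 1.6.}
Does every bounded solution of \eqref{eq} which is not one-dimensional satisfy
$\Theta(u)>\sqrt2$?
\medskip
\addtocounter{theorem}{1}

The paper is organized as follows. Section~2 contains the proof of
Proposition~\ref{key}. In section~3 we combine it with the monotonicity formula and
prove Theorem~\ref{flow}. Section~4 treats cones, where the curvature is unbounded, and
proves Theorem~\ref{gap}. In section~5 we return to the Allen-Cahn equation.

\section{A lower bound for the Gaussian area}

This section is devoted to Proposition~\ref{key}. We denote by $\gamma_\ell$ the
standard Gaussian measure of $\R^\ell$, and we give the space ${\rm Sym}_d$ of symmetric
$d\times d$ matrices the Hilbert-Schmidt norm. For $X\in{\rm Sym}_d$ let
$$
{\mathcal D}(X):=
\begin{cases}
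e^{d-\tr X}\det X&\text{if }X\geq0,\\
0&\text{otherwise.}
\end{cases}
$$
The usual ABP argument uses only that ${\mathcal D}\leq1$. We need the following
improvement.

\begin{lemma}\label{det}
Let $L:\R^\ell\to{\rm Sym}_d$ be linear, and let $S:=\tr(L^*L)$. Then, for every
$B\in{\rm Sym}_d$,
$$
\int_{\R^\ell}{\mathcal D}(B-Ly)\,d\gamma_\ell(y)\leq e^{-\Gamma(S)} .
$$
\end{lemma}

We first derive the proposition from the lemma.

\begin{proof}[Proof of Proposition~\ref{key}]
After a translation and a dilation we may assume that $p=0$ and $t=1$. We may also
assume that $\int_\Sigma|Z|^2G<\infty$. Set
$$
\psi:=\Gamma(|A|^2)-\tfrac12|Z|^2 .
$$
We have to show that $\int_\Sigma\psi\,G\leq F\log F$.

Let $D\subset\Sigma$ be a compact connected smooth domain, with outer conormal $\eta$ if
$\partial D\neq\varnothing$. Let $F_D:=\int_DG$ and $R>0$. Define the constant $c$ by
\begin{equation}\label{defc}
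\int_D\psi\,G+c\,F_D=\int_{\partial D}(R-x\cdot\eta)\,G .
\end{equation}
Since ${\rm div}(G\nabla w)=(\Delta w-x\cdot\nabla w)G$, this is the compatibility
condition for the Neumann problem
$$
\Delta w-x\cdot\nabla w=\psi+c\ \text{ in }D,\qquad
\partial_\eta w=R-x\cdot\eta\ \text{ on }\partial D .
$$
Let $w$ be a smooth solution and put $v:=w+|x|^2/2$, so that $\partial_\eta v=R$ on
$\partial D$. For $x\in D$ and $y$ normal to $\Sigma$ at $x$, define
$$
\Phi(x,y):=\nabla v(x)+y,\qquad X(x,y):=\nabla^2v(x)-\langle A(x),y\rangle .
$$

Let $\xi\in\R^N$ with $|\xi|<R$. The function $v-\xi\cdot x$ has positive outer
derivative on $\partial D$, and so it attains its minimum at an interior point $x$. There
we have $\xi=\Phi(x,y)$ with $y=\xi^\perp$, and $X(x,y)\geq0$. Hence $\Phi$ maps
$\{X\geq0\}$ onto a set containing $B_R$. In frames adapted to the normal bundle, $D\Phi$
is block triangular with diagonal blocks $X$ and the identity. Its Jacobian is therefore
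$\det X$, as in \cite{Br1}. The area formula gives
\begin{equation}\label{area}
\gamma_N(B_R)\leq(2\pi)^{-N/2}\int_D\int_{N_x\Sigma}
e^{-|\Phi|^2/2+\tr X-d}\;{\mathcal D}(X)\,dy\,dx .
\end{equation}

We estimate the exponent. Since $\nabla v=x^\top+\nabla w$ and
$\Delta(|x|^2/2)=d+H\cdot x^\perp$,
\begin{align*}
|\Phi|^2&\geq|x|^2-|x^\perp|^2+2x\cdot\nabla w+|y|^2,\\
\tr X-d&=\Delta w+H\cdot x^\perp-H\cdot y .
\end{align*}
Using the equation for $w$ and $Z=H+x^\perp$, we obtain
\begin{align*}
-\tfrac12|\Phi|^2+\tr X-d
&\leq-\tfrac12|x|^2+\tfrac12|Z|^2-\tfrac12|y+H|^2+\psi+c\\
&=-\tfrac12|x|^2-\tfrac12|y+H|^2+\Gamma(|A|^2)+c .
\end{align*}
For each $x$ we apply Lemma~\ref{det} in the variable $y'=y+H$, with
$Ly'=\langle A,y'\rangle$, $B=\nabla^2v+\langle A,H\rangle$, and $S=|A|^2$. The factor
$e^{\Gamma(|A|^2)}$ cancels, and \eqref{area} becomes $\gamma_N(B_R)\leq e^cF_D$. By
\eqref{defc},
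\begin{equation}\label{onD}
\int_D\psi\,G\leq F_D\log F_D-F_D\log\gamma_N(B_R)+\int_{\partial D}(R+|x|)\,G .
\end{equation}
This inequality also holds if $D$ is not connected. Indeed, we can add it over the
components $D_i$ and use that $F_{D_i}\log F_{D_i}\leq F_{D_i}\log F_D$.

Finally, we exhaust $\Sigma$ by compact domains for which the last integral in
\eqref{onD} tends to $0$. In the first case of the proposition we take
$\Sigma\cap\overline B_{r_j}$, where the coarea formula provides regular radii
$r_j\to\infty$ whose boundary areas grow at most polynomially. In the second case we take
the part of the cone at distance between $1/j$ and $j$ from the vertex, and we use that
$d\geq2$. Letting first $j\to\infty$ and then $R\to\infty$ in \eqref{onD}, we conclude.
\end{proof}

It remains to prove the lemma. We bound ${\mathcal D}$ by a mixture of Gaussians, for
which the integral is explicit.

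\begin{proof}[Proof of Lemma~\ref{det}]
We first claim that
\begin{equation}\label{frob}
{\mathcal D}(X)\leq(1+\varrho)e^{-\varrho},\qquad\text{where }\varrho:=|X-I| .
\end{equation}
We may assume that $X>0$, with eigenvalues $1+a_i$. The inequality
$e^{2a}\leq(1+a)/(1-a)$ for $0\leq a<1$ shows that
$(1+a_i)e^{-a_i}\leq(1+|a_i|)e^{-|a_i|}$. Thus
${\mathcal D}(X)\leq\exp(-\sum_ih(a_i^2))$, where $h(r):=\sqrt r-\log(1+\sqrt r)$. We have
$h(0)=0$, and $h'(r)=1/(2+2\sqrt r)$ is decreasing. Hence $h$ is subadditive and
$\sum_ih(a_i^2)\geq h(\varrho^2)$, which is \eqref{frob}.

Next, differentiating the classical identity
$$
\int_0^\infty r^{-1/2}e^{-ar/2-\varrho^2/(2r)}\,dr=\sqrt{2\pi/a}\;e^{-\sqrt a\,\varrho}
$$
at $a=1$, we find
$$
(1+\varrho)e^{-\varrho}=\int_0^\infty e^{-\varrho^2/(2r)}\,d\nu(r),\qquad
d\nu:=(2\pi)^{-1/2}r^{1/2}e^{-r/2}\,dr .
$$
Here $\nu$ is a probability measure, with $\int r^{-1/2}d\nu=\sqrt{2/\pi}$ and
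$\int r^{-1}d\nu=1$. Completing the square, we have for every $E\in{\rm Sym}_d$
$$
\int_{\R^\ell}e^{-|E-Ly|^2/(2r)}\,d\gamma_\ell(y)
\leq\det\left(I+\frac{L^*L}r\right)^{-1/2}\leq\left(1+\frac Sr\right)^{-1/2}.
$$
We take $E=B-I$. It follows that the integral in the lemma is at most $1-\theta$, where
$$
\theta:=\int_0^\infty\frac{S\,d\nu(r)}{r+S+\sqrt{r(r+S)}}
\geq\int_0^\infty\frac{S\,d\nu(r)}{2r+\frac32S}.
$$
By the Cauchy-Schwarz inequality,
$$
\frac2\pi=\left(\int r^{-1/2}d\nu\right)^2
\leq\left(2+\tfrac32S\right)\int\frac{d\nu}{2r+\frac32S},
$$
and therefore $\theta\geq S/(\pi+\frac{3\pi}4S)$. Since $\frac{3\pi}4-\frac12<2$, we
conclude that
$$
-\log(1-\theta)\geq\frac{\theta}{1-\theta/2}
\geq\frac{S}{\pi+(\frac{3\pi}4-\frac12)S}\geq\Gamma(S).\qedhere
$$
\end{proof}

\section{Growth of the Gaussian area along a flow}

In this section $(\Sigma_t)_{0\leq t\leq T}$ denotes one of the following two families:
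\begin{itemize}
\item $\Sigma_t=M_{\tau_1-t/2}$, where $(M_\tau)$ is as in Theorem~\ref{flow} and
$T/2<\tau_1\leq\tau_0$;
\item a fixed cone, with its vertex removed, over a closed minimal submanifold of
$S^{N-1}$.
\end{itemize}
We fix $p\in\Sigma_0$, and on $\Sigma_t$ we use $G$ and $Z$ with center $p$ and parameter
$t$. The weighted form of Huisken's formula (see \cite{Hu,Ec}) reads
\begin{equation}\label{huisken}
\frac d{dt}\int_{\Sigma_t}v\,G
=\int_{\Sigma_t}\left(\partial_tv+\tfrac12\Delta v\right)G
+\frac12\int_{\Sigma_t}v\,|Z|^2G .
\end{equation}
We will apply it to $v=1$, to $v=|A|^2$ in the case of a flow, and, in the case of a cone,
to a function with bounded derivatives which vanishes to infinite order at the vertex.
The integrations by parts are justified because the volume growth is Euclidean and, for
the flow, all derivatives of $A$ are bounded at positive times.

Define
$$
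F(t):=\int_{\Sigma_t}G,\qquad J(t):=\int_{\Sigma_t}\Gamma(t|A|^2)\,G .
$$
The next lemma turns a lower bound for $J$ into a gap. Recall the constants $\Lambda$ and
$b$ from \eqref{const}.

\begin{lemma}\label{ode}
Let $K>0$ and $T=3/(2bK)$. Assume that, for $0<t\leq T$, we have $F(t)\leq\Theta$ and
\begin{equation}\label{lowerJ}
J(t)\geq\alpha\,\frac{s\,e^{-bs}}{\beta+2s},\qquad\text{where }s:=Kt,
\end{equation}
and where $(\alpha,\beta)$ is either $(0.9,\pi)$ or $(1,\pi+\frac12)$. Then
$\Theta>\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{huisken}, $F'=\frac12\int|Z|^2G\geq0$. Since $p\in\Sigma_0$, it follows that
$1\leq F\leq\Theta$. Proposition~\ref{key} gives $F\log F+tF'\geq J$, and hence
$$
(t\log F)'\geq J/F\geq J/\Theta .
$$
We integrate over $(0,T)$ and substitute $\sigma=bKt$, to get
$$
\Theta\log\Theta\geq\frac1T\int_0^TJ\,dt
\geq\frac{2\alpha}3\int_0^{3/2}\frac{\sigma e^{-\sigma}}{b\beta+2\sigma}\,d\sigma .
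$$
Let $I_j:=\int_0^{3/2}\sigma^je^{-\sigma}d\sigma$. Then
$$
I_1=1-\tfrac52e^{-3/2}=0.44217\ldots,\qquad I_2=2-\tfrac{29}4e^{-3/2}=0.38230\ldots
$$
By the Cauchy-Schwarz inequality,
$$
\Theta\log\Theta\geq\frac{2\alpha}3\,\frac{I_1^2}{b\beta I_1+2I_2}
\geq\frac{0.2947\,\alpha}{b\beta+1.73}.
$$
If $b=1$, the right-hand side exceeds $0.054$ for both choices of $(\alpha,\beta)$, while
$\frac{21}{20}\log\frac{21}{20}<0.0513$. If $b=3/2$, it exceeds $0.0409$ for both choices,
while $\frac{26}{25}\log\frac{26}{25}<0.0408$.
\end{proof}

To verify \eqref{lowerJ} we use the inequality of Simons~\cite{Si}, in the sharp form
given in higher codimension by Li and Li~\cite{LL}. It states that symmetric matrices
$A_1,\dots,A_{N-d}$ satisfy
$$
\sum_{i,j}\langle A_i,A_j\rangle^2+\sum_{i,j}|A_iA_j-A_jA_i|^2
\leq b\Big(\sum_i|A_i|^2\Big)^2 .
$$
Inserted in the evolution equation for $|A|^2$ (see \cite{AB}), it yields
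\begin{equation}\label{simflow}
(\partial_\tau-\Delta)|A|^2\leq2b\,|A|^4
\end{equation}
along a mean curvature flow. Inserted in the identity of Simons, it yields
\begin{equation}\label{simlink}
\tfrac12\Delta_MS\geq(d-1)S-bS^2
\end{equation}
on a minimal submanifold $M^{d-1}\subset S^{N-1}$, where $S$ is the squared norm of the
second fundamental form of $M$ in the sphere.

We can now prove the curvature estimate.

\begin{proof}[Proof of Theorem~\ref{flow}]
Let $Q:=\sup\tau|A|^2$, which is finite, and suppose that $Q>15$. Choose $\tau_1$ and
$p\in M_{\tau_1}$ with $\tau_1|A|^2(p)\geq0.95\,Q$, and set
$$
K:=\frac{Q}{0.95\,\tau_1},\qquad T:=\frac3{2bK}<0.1\,\tau_1 .
$$
Then $|A|^2(p)\geq0.9K$, and $|A|^2\leq K$ on $\Sigma_t=M_{\tau_1-t/2}$ for
$0\leq t\leq T$. By \eqref{simflow},
$$
\left(\partial_t+\tfrac12\Delta\right)|A|^2\geq-bK|A|^2 .
$$
Hence \eqref{huisken} gives $\int_{\Sigma_t}|A|^2G\geq0.9\,Ke^{-bs}$, where $s=Kt$. Since
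$\Gamma(t|A|^2)\geq t|A|^2/(\pi+2s)$, we obtain \eqref{lowerJ} with
$(\alpha,\beta)=(0.9,\pi)$. But $F\leq\Lambda$ by hypothesis, and this contradicts
Lemma~\ref{ode}.
\end{proof}

\section{The density of minimal cones}

Here we prove Theorem~\ref{gap}. Let $M$ be as in its part (a). Minimal curves are
geodesics, and thus $d\geq3$. Let $C$ be the cone over $M$ and $r:=|x|$. We extend $S$ to
$C$ as a function homogeneous of degree zero, so that $|A|^2=S/r^2$ on $C$. Choose
$p\in M$ with
$$
S(p)=K:=\max_MS>0 .
$$
Evaluating \eqref{simlink} at $p$, we find
\begin{equation}\label{Klow}
bK\geq d-1,\qquad\text{and in particular }K\geq4/3 .
\end{equation}

The curvature of $C$ is unbounded near the vertex, and the argument of the previous
section does not apply directly. We multiply $S$ by a radial weight which vanishes at the
vertex and costs almost nothing at $p$.

\begin{lemma}\label{cone}
For $\Sigma_t=C$ and this choice of $p$ and $K$, inequality \eqref{lowerJ} holds for all
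$t>0$ with $(\alpha,\beta)=(1,\pi+\frac12)$.
\end{lemma}

\begin{proof}
Fix $t_1>0$, and let
$$
s:=Kt_1,\qquad\mu:=d-\tfrac54,\qquad\kappa:=bK-\mu .
$$
By \eqref{Klow}, $\kappa>0$. The function $\phi:=S/K$ takes values in $[0,1]$, and
\eqref{simlink} gives
\begin{equation}\label{phi}
\tfrac12\Delta\phi\geq-\frac{bK-(d-1)}{r^2}\,\phi=-\frac{\kappa-\frac14}{r^2}\,\phi
\qquad\text{on }C .
\end{equation}
For $0\leq t\leq t_1$ define
$$
q:=\frac{\kappa(t_1-t)}{r^2},\qquad P:=r^2+\frac{2s}\pi+d\,(t_1-t),\qquad
\chi:=\frac{e^{-q}}P .
$$

We claim that $\phi\chi$ is a subsolution for $\partial_t+\frac12\Delta$. On radial
functions, $\Delta=\partial_r^2+(d-1)r^{-1}\partial_r$. In particular,
$(\partial_t+\frac12\Delta)P=0$. Writing $z:=r^2/P$, we compute
\begin{gather*}
\left(\partial_t+\tfrac12\Delta\right)(-q)=\frac{\kappa+(d-4)q}{r^2},\qquad
\left(\partial_t+\tfrac12\Delta\right)(-\log P)=\frac{2z^2}{r^2},\\
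\tfrac12|\nabla\log\chi|^2=\frac{2(q-z)^2}{r^2}.
\end{gather*}
We add these three terms and use that $d\geq3$, $q\geq0$, and $2z^2+2(q-z)^2\geq q^2$. The
result is
$$
\frac{\partial_t\chi+\frac12\Delta\chi}{\chi}\geq\frac{\kappa-q+q^2}{r^2}
\geq\frac{\kappa-\frac14}{r^2}.
$$
Since $\nabla\phi\cdot\nabla\chi=0$, this and \eqref{phi} prove the claim.

For $t<t_1$, the function $\phi\chi$ vanishes to infinite order at the vertex. Thus
\eqref{huisken} shows that $\int_C\phi\chi\,G$ is nondecreasing in $(0,t_1)$, and it is
continuous at $t_1$ by dominated convergence. Its limit as $t\to0$ is at least the value
of $\phi\chi$ at $(p,0)$. At time $t_1$ we have
$$
\Gamma(t_1|A|^2)=\frac{s\phi}{\pi r^2+2s\phi}\geq\frac{s\phi}{\pi r^2+2s}
=\frac s\pi\,\phi\chi .
$$
Since $\phi(p)=1$, $|p|=1$, and $\kappa t_1=bs-\mu t_1$, it follows that
$$
J(t_1)\geq\frac{s\,e^{-\kappa t_1}}{\pi(1+d\,t_1)+2s}
\geq s\,e^{-bs}\,\frac{1+\mu t_1}{\pi(1+d\,t_1)+2s}.
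$$

To finish, we write
$$
\frac{\pi(1+d\,t_1)+2s}{1+\mu t_1}=\pi+2s+\varepsilon,\qquad
\varepsilon:=\frac{t_1\left(\frac{5\pi}4-2\mu s\right)}{1+\mu t_1},
$$
and we check that $\varepsilon\leq\frac12$. We may assume that $\varepsilon>0$. For fixed
$s$, the expression defining $\varepsilon$ is then decreasing in $\mu$ and increasing in
$t_1$. We have $\mu\geq\frac74$ and, by \eqref{Klow}, $t_1\leq\frac34s$. Therefore
$$
\varepsilon\leq\frac{\frac34s\left(\frac{5\pi}4-\frac72s\right)}{1+\frac{21}{16}s}.
$$
This is at most $\frac12$ if
$\frac{21}8s^2-(\frac{15\pi}{16}-\frac{21}{32})s+\frac12\geq0$. The last inequality holds
for all $s$, because $0<\frac{15\pi}{16}-\frac{21}{32}<2.29$ and $2.29^2<\frac{21}4$.
\end{proof}

Part (a) now follows, and part (b) is obtained from it by dimension reduction.

\begin{proof}[Proof of Theorem~\ref{gap}]
(a) Let $\Theta:=|M|/|S^{d-1}|$. Since $C$ is a cone, $F(t)$ equals the Gaussian area of
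$C$ with center $p/\sqrt t$ and parameter $1$. Hence $F(t)\to\Theta$ as $t\to\infty$. As $F$
is nondecreasing, $F\leq\Theta$. Lemmas~\ref{cone} and~\ref{ode} give $\Theta>\Lambda$.

(b) We use standard facts on tangent cones, which can be found in \cite{Sim}. Every
tangent cone of $V$ is a stationary integral cone with the same density. It is therefore
enough to show that a nonzero stationary integral $d$-cone $C$ with density
$\Theta\leq\Lambda$ at the origin is a plane of multiplicity one. We argue by induction on
$d$, with $N-d$ fixed.

If $d=1$, then $C$ is a sum of $2\Theta<3$ half-lines, counted with multiplicity. By
stationarity there are two of them and they are opposite.

Let $d\geq2$, and let $x\neq0$ belong to the support of $C$. A tangent cone to $C$ at $x$
has the form $\R\times C'$, where $C'$ is a stationary integral $(d-1)$-cone in $\R^{N-1}$
with density at most $\Theta$. By induction, $C$ has density $1$ at $x$. By Allard's
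theorem~\cite{Al}, $C$ is a smooth submanifold of multiplicity one near $x$. Thus $C$ is
the cone over a closed embedded minimal submanifold $M\subset S^{N-1}$ with
$|M|=\Theta\,|S^{d-1}|$. By (a), $M$ is totally geodesic. It is then a union of great
spheres, and there is only one since $\Theta<2$.
\end{proof}

\section{One-dimensional symmetry}

We finally prove our result for the Allen-Cahn equation. For a bounded solution $u$ of
\eqref{eq} and $\varepsilon>0$, set $u_\varepsilon(x):=u(x/\varepsilon)$ and
$$
d\mu_\varepsilon:=\frac1{\sigma_0}\left\{\frac\varepsilon2|\nabla u_\varepsilon|^2
+\frac{(1-u_\varepsilon^2)^2}{4\varepsilon}\right\}dx .
$$
We use the theorem of Hutchinson and Tonegawa~\cite{HT} in the following form. If the
measures $\mu_\varepsilon$ are locally uniformly bounded, then along a sequence
$\varepsilon\to0$ they converge weakly to the weight measure $\|V\|$ of a stationary
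integral $(n-1)$-varifold $V$ in $\R^n$.

\begin{proof}[Proof of Theorem~\ref{main}]
By the definition of $\Theta(u)$, for every $r>0$ we have
$$
\mu_\varepsilon(B_r)\longrightarrow\Theta(u)\,\omega_{n-1}r^{n-1}
\qquad\text{as }\varepsilon\to0 .
$$
Since $\Theta(u)$ is finite, the limit varifold $V$ exists, and
$\|V\|(B_r)=\Theta(u)\,\omega_{n-1}r^{n-1}$ for all $r>0$. If $\Theta(u)>0$, the origin
belongs to the support of $V$, and the density of $V$ there is $\Theta(u)\leq21/20$.
Theorem~\ref{gap}(b), in codimension one, then gives $\Theta(u)=1$. Thus $\Theta(u)\leq1$
in all cases, and $u$ is one-dimensional by Theorem~\ref{wang}.
\end{proof}

\end{document}
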